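\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\eqdef}{\overset{\mbox{\tiny{def}}}{=}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\hp}{\hat p}
\newcommand{\hq}{\hat q}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Dv}{Div}
\DeclareMathOperator{\supp}{supp}

\title[Global solutions for the relativistic Landau--Fermi--Dirac equation]{Global Smooth Solutions for the Inhomogeneous Relativistic Landau--Fermi--Dirac Equation with Coulomb Interactions}
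\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the spatially inhomogeneous relativistic Landau--Fermi--Dirac equation in three dimensions has a unique global smooth solution for every smooth initial datum that decays rapidly in momentum, obeys the Pauli bound and has no vacuum. No smallness or symmetry is assumed. For the relativistic Landau equation itself we prove that large periodic data of this kind have a unique smooth solution, which continues for as long as it stays bounded. Both results follow from a new a priori estimate: bounded solutions cannot lose their momentum decay in finite time.
\end{abstract}

\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Introduction}

This article concerns the Cauchy problem for a relativistic gas with Coulomb collisions, far from equilibrium and with full dependence on the space variable. The collision operator is that of Beliaev and Budker \cite{BB}. When the particles are fermions, such as the electrons of a dense plasma, it carries an additional factor that expresses the exclusion principle. We treat the two models together:
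\begin{equation}\label{eq}
\partial_t f+\hp\cdot\nabla_x f=\mathcal C(f),\qquad f(0)=f_0 .
\end{equation}
The unknown is $f=f(t,x,p)\ge0$ with $x,p\in\R^3$. The energy is $p^0=\sqrt{1+|p|^2}$ and the velocity is $\hp=p/p^0$. The collision operator is
\begin{equation}\label{coll}
\mathcal C(f)(p)=\dv_p\int_{\R^3}\Phi(p,q)\big[g(q)\nabla f(p)-g(p)\nabla f(q)\big]\ud q,
\end{equation}
where
\[
g=G(f),\qquad G(z)=z(1-\eps z),\qquad \eps\in\{0,1\}.
\]
For $\eps=0$ this is the relativistic Landau equation. For $\eps=1$ it is the relativistic Landau--Fermi--Dirac equation, which preserves the Pauli bound $f\le1$. With $\gamma=p^0q^0-p\cdot q\ge1$, the kernel is $\Phi=\Lambda S$, where
\begin{equation}\label{kernel}
\begin{split}
\Lambda&=\frac{\gamma^2}{p^0q^0}(\gamma^2-1)^{-3/2},\\
S&=(\gamma^2-1)\Id-(p-q)\otimes(p-q)+(\gamma-1)(p\otimes q+q\otimes p).
\end{split}
\end{equation}

Our main result, Theorem \ref{main}, is that for $\eps=1$ smooth solutions of any size are global. As far as we know, this is the first such theorem for a spatially inhomogeneous relativistic equation of Landau type. For $\eps=0$ we show that a singularity can form only if $f$ itself becomes unbounded.

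The difficulty is that a bound on $f$ does not bound the collision frequency. Suppose that $f$ has size one for $|p|\le P$. For the non-relativistic Coulomb kernel the collision frequency is then of order one, whatever $P$ is. The kernel \eqref{kernel} is homogeneous of degree zero at high energy, and the frequency is of order $P$. A comparison argument therefore suggests only $P'\lesssim P^2$, which allows the density and the temperature to blow up in finite time. We exclude this by using the transport term and the conservation of energy.

\subsection{The literature}
Lemou \cite{Lemou} studied the linearized relativistic and quantum Landau operators. Global classical solutions near equilibrium, including the coupling to Maxwell's equations, were constructed by Strain and Guo \cite{SG} on the torus and by Yang and Yu \cite{YY} in the whole space. For large spatially homogeneous data, Strain and Taskovi\'c \cite{ST} constructed weak solutions. Strain and Wang \cite{SW} proved uniqueness under the condition $(p^0)^7f\in L^1_t(L^1_p\cap L^\infty_p)$, following Fournier's work \cite{Fournier} on the non-relativistic equation.

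The closest result for \eqref{eq} is that of Henderson, Snelson, Tarfulea and Taskovi\'c \cite{HSTT}. For $\eps=0$ they proved decay and regularity estimates of all orders under three conditions on the solution: $f$ is bounded, the energy density is bounded above, and the mass density is bounded below. They list short-time existence for large data as an open problem. For smooth periodic data without vacuum, we prove existence and remove both conditions on the densities.

In the non-relativistic Coulomb case, Guillen and Silvestre \cite{GS} showed that spatially homogeneous solutions do not blow up. For the inhomogeneous Landau--Fermi--Dirac equation, Sampaio \cite{Sampaio} constructed global weak solutions, and Golding and Henderson \cite{GH} recently constructed global smooth ones. The idea that a bound on $f$ should by itself propagate decay, and so give global regularity for fermions, is taken from \cite{GH} and the related paper \cite{GHS}. Their proof is a comparison argument. As explained in \cite{GH}, it does not close for kernels that decay more slowly than the non-relativistic Coulomb kernel.

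Our main tool is Serre's compensated integrability \cite{Serre}. It was applied to kinetic equations already in \cite{Serre}, and recently to moment propagation for the Vlasov--Poisson system in \cite{Wang}. Versions involving several tensors appear in \cite{Serre2}. The decomposition into angular caps, followed by a Lorentz rescaling, is borrowed from the theory of bilinear estimates for the wave equation; see for example \cite{Wolff}.

\subsection{Notations}
We write $\T^3$ for a cubic torus of any side length, and $\|h\|_{L^\infty_m}=\sup (p^0)^m|h|$. The symbols $\nabla$, $D^2$ and $\dv$ without a subscript act on $p$. For a matrix $A\ge0$ we put $|\xi|_A^2=A\xi\cdot\xi$. We set $V(p)=(1,\hp)\in\R^4$. We define $r=r(p,q)\ge0$ and $\theta=\theta(p,q)\in(0,\sqrt2)$ by $\cosh r=\gamma$ and
\begin{equation}\label{theta}
\theta^2\eqdef 1-\hp\cdot\hq=\frac{\gamma}{p^0q^0}=\frac12\Big(|\hp-\hq|^2+(p^0)^{-2}+(q^0)^{-2}\Big).
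\end{equation}
At high energy $\theta$ is essentially the angle between $p$ and $q$.

In Sections \ref{sec:int}--\ref{sec:point} the letters $\lambda,\mu$ denote powers of $2$, and $\Sigma_\lambda=\{\lambda\le p^0<2\lambda\}$. This set is empty if $\lambda<1$. For every $p$ and every $\vt>0$,
\begin{equation}\label{cone}
\big|\{q\in\Sigma_\mu:\theta(p,q)\le\vt\}\big|\lesssim\mu^3\vt^2 .
\end{equation}
Indeed, for small $\vt$, \eqref{theta} confines $q$ to a cone of aperture $O(\vt)$ around $p$. We use the following functions of $(t,x)$:
\[
n=\int f\ud p,\qquad n_\lambda=\int_{\Sigma_\lambda}f\ud p,\qquad \nu=\int f\,\frac{\ud p}{p^0},\qquad a=\int g\ud p .
\]

\subsection{Classical solutions}
\begin{definition}
A classical solution of \eqref{eq} on a time interval is a $C^\infty$ solution with $f\ge0$ and $\eps f\le1$, such that $f$ and all its derivatives decay faster than every power of $p^0$, locally uniformly in $(t,x)$. A function $f_0(x,p)$ is an admissible datum if it has the same smoothness, bounds and decay, and $\int f_0(x,p)\ud p>0$ for every $x$.
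\end{definition}

Let $b(p,q)=\dv_q\Phi=2\Lambda(\gamma p-q)$; see \cite[Lemma 3]{SG} or Lemma \ref{ident} below. Define
\[
A[h]=\int\Phi(p,q)h(q)\ud q,\qquad B[h]=\int b(p,q)h(q)\ud q .
\]
With $A=A[g]$ and $B=B[f]$ we have $\mathcal C(f)=\dv(A\nabla f+Bg)$. For a test function $\psi(p)$, put $\LL\psi=\dv_p(\Phi\nabla\psi)$. Then
\begin{equation}\label{weak}
\int\mathcal C(f)\psi\ud p=\iint\big[f(p)g(q)\,\LL\psi-g(p)f(q)\,b\cdot\nabla\psi\big]\ud q\ud p .
\end{equation}

\subsection{Main results}
Most of the article is devoted to the following estimate. It requires no lower bound on $f$ or on the diffusion matrix.

\begin{proposition}[Main Decay Estimate]\label{decay}
Let $\eps\in\{0,1\}$ and $T\le\bar T$. Let $f$ be a classical solution on $[0,T]\times\T^3\times\R^3$ with $f\le K$. Then for every $m\ge0$,
\[
\sup_{0\le t\le T}\|f(t)\|_{L^\infty_m}\le C .
\]
The constant depends only on $m$, $\bar T$, $K$, the torus, and finitely many of the norms $\|f_0\|_{L^\infty_k}$.
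\end{proposition}

\begin{theorem}[Main Theorem]\label{main}
(i) Let $\eps=1$, and let $f_0$ be an admissible datum on $\R^3\times\R^3$. Then \eqref{eq} has a unique classical solution on $[0,\infty)$.

(ii) Let $\eps=0$, and let $f_0$ be an admissible datum on $\T^3\times\R^3$. Then \eqref{eq} has a unique classical solution on a maximal interval $[0,T_*)$, with $T_*>0$. If $T_*<\infty$, then
\[
\limsup_{t\uparrow T_*}\|f(t)\|_{L^\infty}=\infty .
\]
\end{theorem}

Part (i) has no condition as $|x|\to\infty$, so it covers both periodic data and data of finite mass. Part (ii) remains conditional: we do not prove that solutions with $\eps=0$ stay bounded.

\subsection{A summary of the argument}
The growth of the second moment of $f$ is controlled by $\iint n^2\ud x\ud t$. The central step is to bound this integral by a power less than one of the second moment and of the integral itself.

\noindent$\bullet$ Serre's inequality bounds the determinant of the tensor $\int V\otimes Vf\ud p$ in $L^{1/3}_{t,x}$. Since $f$ is bounded, the determinant controls the number of pairs of particles that meet at an angle $\theta\ge\vt$. The resulting estimate loses a factor $\vt^{-4/3}$.

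\noindent$\bullet$ This loss is too large for nearly parallel particles. To reduce it we restrict the tensor to a cap of size $\vt$ and rescale space-time. The price is the flux of particles through the boundary of the cap.

\noindent$\bullet$ We estimate the flux by the entropy dissipation and by the total angular diffusion inside the cap. An exact formula for $\LL\log(1-u\cdot\hp)$ shows that the angular diffusion cannot concentrate in a few caps. Together these estimates give the power $83/84$, up to an arbitrarily small loss.

\noindent$\bullet$ All higher moments follow by induction. A De Giorgi iteration turns them into pointwise bounds. There Serre's inequality replaces the usual hypoelliptic gain of integrability, which is why no ellipticity is needed.

\subsection{Outline of the rest of the article}
Section \ref{sec:coef} contains the pointwise estimates of the kernel, and Section \ref{sec:int} the bilinear space-time estimate. The moments are bounded in Section \ref{sec:main}, and Proposition \ref{decay} is proved in Section \ref{sec:point}. Section \ref{sec:local} gives the local theory, and Section \ref{sec:proof} completes the proof of Theorem \ref{main}.

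\section{Estimates of the coefficients}\label{sec:coef}

We give $\R^3_p$ the hyperbolic metric of the mass shell, and mark the corresponding objects with a subscript $H$. The inverse metric is $\Id+p\otimes p$, the volume is $\ud p/p^0$, and the distance is $r(p,q)$. Lorentz transformations act as isometries, and $e^{-r}\le q^0/p^0\le e^r$. Since $\sinh r\,\nabla_Hr=\nabla_H\gamma=\gamma p-q$, formula \eqref{kernel} becomes
\begin{equation}\label{geom}
\Phi=\frac{\cosh^2r}{p^0q^0\sinh r}\big(\Id+p\otimes p-\nabla_Hr\otimes\nabla_Hr\big),\qquad b=\frac{2\coth^2r}{p^0q^0}\nabla_Hr .
\end{equation}

\begin{lemma}\label{ident}
Let $\ell_p=u^0p^0-u\cdot p$, where $(u^0,u)\in\R^4$, and let $\kappa=(u^0)^2-|u|^2$. Then
\begin{gather}
|\nabla\ell|_\Phi^2=\Lambda\big(2\gamma\ell_p\ell_q-\ell_p^2-\ell_q^2-\kappa\sinh^2r\big),\label{id1}\\
\LL\ell=2\Lambda(\gamma\ell_q-\ell_p),\qquad b\cdot\nabla\ell=2\Lambda(\gamma\ell_p-\ell_q).\label{id2}
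\end{gather}
If $\ell>0$, then
\begin{equation}\label{id3}
\LL\log\ell=\Lambda\Big(\frac{\kappa\sinh^2r+\ell_q^2}{\ell_p^2}-1\Big).
\end{equation}
Moreover,
\begin{equation}\label{divB}
p^0\dv B[h]=8\pi h+4\int\coth r\;h(q)\frac{\ud q}{q^0}.
\end{equation}
\end{lemma}

\begin{proof}
We have $|\nabla\ell|_H^2=\ell^2-\kappa$ and $\sinh r\,\partial_r\ell=\gamma\ell_p-\ell_q$. These give \eqref{id1} and the formula for $b\cdot\nabla\ell$. For a vector field $Y$ we have $p^0\dv Y=\dv_H(p^0Y)$. Hence, by \eqref{geom}, $\LL$ is $\cosh^2r/(p^0q^0\sinh r)$ times the Laplacian of the geodesic sphere centered at $q$. The hyperbolic Hessian of $\ell$ is $\ell$ times the metric, so this Laplacian sends $\ell$ to $2\ell-2\coth r\,\partial_r\ell$. This gives $\LL\ell$, and \eqref{id3} follows by the chain rule. Finally, in polar coordinates $\dv_H(\coth^2r\,\nabla_Hr)=2\coth r+4\pi\delta_q$, which is \eqref{divB}.
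\end{proof}

By \eqref{id2}, the integrand of \eqref{weak} is antisymmetric when $\psi=\ell$. Thus mass, momentum and energy are locally conserved.

We will always split collisions into the regions $r\le1$ and $r\ge1$. Call $\psi$ \emph{regular} if $\psi$ and its first two hyperbolic derivatives are $O(1)$. Examples are $\hp$, and $\chi(p^0/\lambda)$ when $\chi$ is smooth and $\chi'$ has compact support. For regular $\psi$, \eqref{geom} gives
\begin{equation}\label{near}
\int_{r\le1}\big(|\nabla\psi|_\Phi^2+|b\cdot\nabla\psi|+|\LL\psi|\big)\ud q\lesssim\frac1{p^0}\int_{r\le1}\frac1{r^2}\frac{\ud q}{q^0}\lesssim\frac1{p^0}.
\end{equation}
The first two terms need only $|\nabla\psi|_H\lesssim1$.

\begin{lemma}\label{far}
If $r\ge1$, then
\begin{gather*}
|\nabla p^0|_\Phi\lesssim1,\qquad |\LL p^0|\lesssim\frac1{p^0},\qquad |\nabla\hp_i|_\Phi\lesssim\frac{\theta}{p^0},\qquad |\LL\hp_i|\lesssim\frac1{(p^0)^2},\\
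b\cdot\nabla p^0\ge\frac2{q^0}-\frac{C}{p^0\gamma},\qquad |b\cdot\nabla\psi|\lesssim\frac{|\nabla\psi|_H}{p^0q^0}.
\end{gather*}
\end{lemma}

\begin{proof}
Here $1\le p^0q^0\gamma\Lambda\lesssim1$ and $p^0\le2\gamma q^0$. The three statements about $p^0$ follow from \eqref{id1} and \eqref{id2} with $\ell=p^0$. The bounds on $|\nabla\hp_i|_\Phi$ and $b\cdot\nabla\psi$ follow from \eqref{geom} and $|\nabla\hp_i|_H\le1/p^0$. Applying $\LL$ to $p_i=p^0\hp_i$ and using \eqref{id2}, we find
\[
p^0\LL\hp_i=2\Lambda\gamma q^0(\hq_i-\hp_i)-2\Phi\nabla p^0\cdot\nabla\hp_i=O(1/p^0).\qedhere
\]
\end{proof}

\begin{lemma}\label{eucl}
Let $\KK h(p)=\int\coth^2r\,|h(q)|\ud q$. Then
\begin{equation}\label{upper}
|A[h]|+|\dv A[h]|+|B[h]|\lesssim\KK h\lesssim\|h\|_{L^1}+\big(p^0\|h\|_{L^\infty}\big)^{2/3}\|h\|_{L^1}^{1/3}.
\end{equation}
Also $\KK h\lesssim\|h\|_{L^\infty_4}$. If $h\ge0$ and $h\ne0$, then for all $p$,
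\begin{equation}\label{lower}
A[h]\gtrsim\|h\|_{L^1}^2\,\|h\|_{L^\infty_5}^{-1}\,\Id .
\end{equation}
\end{lemma}

\begin{proof}
We use the decomposition of $S$ from \cite{ST}; see also \cite[Proposition 2.1]{SW}. With $v_1=p^0q^0(\hp-\hq)$ and $v_2=p\times q\perp v_1$, it reads
\[
S=|v_1|^2\Id-v_1\otimes v_1-v_2\otimes v_2,\qquad |v_1|^2-|v_2|^2=\sinh^2r .
\]
Thus $|S|\le2p^0q^0\gamma$, and $|\Phi|\lesssim1$ for $r\ge1$. By \eqref{geom}, $|\Phi|\lesssim1/r$ for $r\le1$, and $|b|\le2\coth^2r$ everywhere. Also $\dv_p\Phi=b(q,p)$. This proves the first inequality in \eqref{upper}. For $\rho\le1$ we have $\int_{r\le\rho}r^{-2}\ud q\lesssim p^0\rho$. Both bounds on $\KK h$ follow by splitting the integral at a suitable $r=\rho$.

The decomposition also shows that $S$ dominates $\sinh^2r$ times the projection onto $v_1^\perp$. Since $\Lambda\sinh^2r\ge\theta^2$, we obtain $|\xi|_\Phi^2\ge\frac12|\xi\times(\hp-\hq)|^2$. We have $\ud q=(q^0)^5\ud\hq$. So the set of $q$ for which $\hq$ lies within $\rho$ of a given line carries $h$-mass at most $2\pi\rho^2\|h\|_{L^\infty_5}$. Choosing $\rho$ to make this equal to $\frac12\|h\|_{L^1}$ proves \eqref{lower}.
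\end{proof}

\section{Estimates of the integrals}\label{sec:int}

In Sections \ref{sec:int}--\ref{sec:point}, $f$ is as in Proposition \ref{decay}, and constants may depend on the quantities listed there. Note that $0\le g\le f\le K$. Let $\QQ=[0,T]\times\T^3$; integrals over $\QQ$ are taken with respect to $\ud x\ud t$. Define
\begin{gather*}
N(\lambda)=\sup_{t\le T}\iint_{p^0\ge\lambda}f\ud p\ud x,\qquad I(\mu,\lambda)=\int_\QQ n_\mu n_\lambda,\\
X(\lambda)=\lambda^{-2}\sum_{\mu}\sum_{\lambda'\ge\lambda}I(\mu,\lambda'),\qquad E(\lambda)=N(\lambda)+X(\lambda).
\end{gather*}
Conservation of energy gives $N(\lambda)\lesssim\lambda^{-1}$. Let $N_0(\lambda)=\iint_{p^0\ge\lambda}f_0$, which decays faster than every power of $\lambda$.

\begin{lemma}[Mass balance]\label{mass}
For $\lambda\ge1$,
\[
N(\lambda)+\frac1\lambda\int_\QQ\nu\int_{\Sigma_\lambda}g\ud p\lesssim N_0(\lambda/2)+\frac{N(\lambda/2)}\lambda+X(\lambda/2).
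\]
\end{lemma}

\begin{proof}
Use \eqref{weak} with $\psi=\chi(p^0/\lambda)$. Here $\chi$ is smooth and nondecreasing, $\chi=0$ on $[0,\frac12]$, $\chi=1$ on $[4,\infty)$, and $\chi'>0$ on $(\frac12,4)$. By \eqref{near}, the region $r\le1$ contributes $O(N(\lambda/2)/\lambda)$. For $r\ge1$, Lemma \ref{far} gives
\[
|\LL\psi|\lesssim\lambda^{-2},\qquad -b\cdot\nabla\psi\le-\frac{2\chi'(p^0/\lambda)}{\lambda q^0}+C\lambda^{-2},
\]
and both left sides vanish for $p^0\le\lambda/2$. We conclude by integrating in $(t,x)$ and using $\int_{r\ge1}f\ud q/q^0\ge\nu-C$.
\end{proof}

For a $4\times4$ matrix field $\TT$ on $\QQ$, let $\Dv\TT$ be its row-wise divergence in $(t,x)$, and set
\[
[\TT]\eqdef\int_\QQ\big(|\TT|+|\Dv\TT|\big)+\int_{\T^3}\big(|\TT(0,x)|+|\TT(T,x)|\big)\ud x .
\]

\begin{lemma}[Serre \cite{Serre}]\label{serre}
Let $\TT\in C^1(\QQ)$ be symmetric and positive semi-definite, and let $W$ be a constant invertible matrix. Then
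\[
\int_\QQ(\det\TT)^{1/3}\lesssim|\det W|^{-1/3}\,[W\TT]^{4/3}.
\]
\end{lemma}

\begin{proof}
Theorem 2.3 of \cite{Serre} contains the following statement. If $\mathbf S$ is a bounded, compactly supported, symmetric, positive semi-definite tensor on $\R^4$ whose divergence is a finite measure, then $\int(\det\mathbf S)^{1/3}\le C\|\Dv\mathbf S\|_{\mathcal M}^{4/3}$. Let $\TT'=\mathbf 1_{[0,T]}(t)\varphi(x)\TT$, where $0\le\varphi\in C_c^\infty(\R^3)$ equals one on a period cell. Then $\|W\Dv\TT'\|_{\mathcal M}\lesssim[W\TT]$. Apply the theorem to $\mathbf S(y)=W\TT'(W^{-1}y)W^\top$, whose divergence is $(W\Dv\TT')(W^{-1}y)$.
\end{proof}

The next lemma is where the boundedness of $f$ is used in an essential way.

\begin{lemma}[Lower bound for the determinant]\label{det}
For $i=1,2$, let $0\le f_i(p)\lesssim1$ be supported in $\{p^0\le R_i\}$. Suppose that $\int V\otimes Vf_i\ud p\le e_i\TT$ for a symmetric matrix $\TT$ and numbers $e_i>0$. Then for every $\vt>0$,
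\[
\iint_{\theta\ge\vt}f_1(p)f_2(q)\ud p\ud q\lesssim\vt^{-4/3}R_1R_2\,(e_1e_2)^{2/3}(\det\TT)^{1/3}.
\]
\end{lemma}

\begin{proof}
By approximation we may assume $\Delta=\det\TT>0$. Let $z(p)=V\cdot\TT^{-1}V$. Taking a trace gives $\int zf_i\ud p\le4e_i$.

Fix $q$ and $s>0$. We claim that
\begin{equation}\label{ellipsoid}
\big|\{p:\ p^0\le R_1,\ z(p)\le s,\ \theta(p,q)\ge\vt\}\big|\lesssim\vt^{-2}R_1^3\,s^{3/2}\big(z(q)\Delta\big)^{1/2}.
\end{equation}
Let $O$ be the Lorentz boost that sends $(q^0,q)$ to $(1,0)$. Put $\TT_*=O\TT O^\top$ and $(\gamma,p_*)=O(p^0,p)$. For $p$ in the set above, $(\gamma,p_*)$ lies in the ellipsoid $\{y\cdot\TT_*^{-1}y\le R_1^2s\}$. The projection of this ellipsoid onto the last three coordinates has volume $\frac{4\pi}3(R_1^2s)^{3/2}\Delta_*^{1/2}$, where $\Delta_*$ is the spatial $3\times3$ minor of $\TT_*$. By Cramer's rule,
\[
\Delta_*=\Delta\,(\TT_*^{-1})_{00}=\Delta\,(q^0)^2z(q).
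\]
The measure $\ud p/p^0$ is Lorentz invariant, so $\ud p=p^0\ud p_*/\gamma=\ud p_*/(q^0\theta^2)$. This proves \eqref{ellipsoid}.

For $s_1,s_2\in2^{\mathbb Z}$, consider the part of the double integral where $z(p)\in[s_1,2s_1)$ and $z(q)\in[s_2,2s_2)$. By Chebyshev's inequality and \eqref{ellipsoid}, it is bounded by a constant times each of
\[
\frac{e_1e_2}{s_1s_2},\qquad \frac{e_2R_1^3\Delta^{1/2}}{\vt^2}s_1^{3/2}s_2^{-1/2},\qquad \frac{e_1R_2^3\Delta^{1/2}}{\vt^2}s_1^{-1/2}s_2^{3/2}.
\]
The three exponent vectors span $\R^2$ and add up to zero. Hence the minimum of the three bounds decays exponentially in $(\log s_1,\log s_2)$ away from the point where they agree. Its sum is therefore bounded by a constant times their geometric mean, which is the stated quantity.
\end{proof}

\begin{proposition}[Bilinear estimate]\label{bilinear}
Let $e_\lambda=\min\{\lambda^{-1},E(\lambda/4)\}$ and $w_\lambda=\lambda e_\lambda^{2/3}$. For all $\mu,\lambda\ge1$ and $\vt>0$,
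\begin{gather}
\int_\QQ\int_{\Sigma_\lambda}\int_{\Sigma_\mu}\mathbf 1_{\theta\ge\vt}\,f(p)f(q)\ud q\ud p\lesssim\vt^{-4/3}w_\mu w_\lambda,\label{bil1}\\
I(\mu,\lambda)\lesssim(w_\mu w_\lambda)^{3/5}\big(\mu^3N(\lambda)\big)^{2/5}.\label{bil2}
\end{gather}
\end{proposition}

\begin{proof}
We first find a tensor $\TT_\lambda\ge\int_{\Sigma_\lambda}V\otimes Vf\ud p$ with $[\TT_\lambda]\lesssim e_\lambda$. There are two candidates. The first is $\lambda^{-1}\int p^0\,V\otimes Vf\ud p$. By the conservation laws it is divergence free, and $[\TT_\lambda]\lesssim\lambda^{-1}$.

The second is $\int\zeta\,V\otimes Vf\ud p$. Here $\zeta=\zeta(p^0/\lambda)\ge0$ is a smooth cutoff, equal to one on $\Sigma_\lambda$ and supported in $\{\lambda/2\le p^0\le4\lambda\}$. Its divergence is $\int\mathcal C(f)\zeta V\ud p$. By \eqref{weak}, \eqref{near} and Lemma \ref{far}, this is bounded by a constant times
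\[
\int_{\supp\zeta}\Big(\frac f\lambda+\frac{nf}{\lambda^2}+\frac{\nu g}\lambda\Big)\ud p .
\]
Lemma \ref{mass} then gives $[\TT_\lambda]\lesssim E(\lambda/4)$.

We may assume $e_\mu e_\lambda>0$, since otherwise $f$ vanishes on one of the shells. Lemmas \ref{det} and \ref{serre}, with $\TT=\TT_\mu/e_\mu+\TT_\lambda/e_\lambda$ and $W=\Id$, give \eqref{bil1}. By \eqref{cone}, the pairs with $\theta\le\vt$ contribute $O(\mu^3\vt^2N(\lambda))$ to $I(\mu,\lambda)$. Optimizing in $\vt$ gives \eqref{bil2}.
\end{proof}

\section{The main integral inequality}\label{sec:main}

Define the finite quantity
\[
M\eqdef1+\sup_{t\le T}\iint(p^0)^2f\ud p\ud x+\int_\QQ n^2 .
\]
In this section $\eta>0$ is arbitrarily small, and constants may depend on it.

\begin{proposition}[Main Integral Inequality]\label{integral}
For $\lambda\ge M^{2/3}$,
\[
I(\lambda,\lambda)\lesssim\lambda^\eta\Big(\lambda^{-2/7}M^{8/7}+M^{83/84}\min\big\{(\lambda/M)^{1/7},(M/\lambda)^{3/28}\big\}\Big).
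\]
\end{proposition}

We first record what Section \ref{sec:int} gives in terms of $M$. Clearly $E(\lambda)\lesssim M\lambda^{-2}$. Therefore
\begin{equation}\label{basic}
\begin{gathered}
N(\lambda)\lesssim\min\{\lambda^{-1},M\lambda^{-2}\},\qquad w_\lambda\lesssim\min\{\lambda^{1/3},M^{2/3}\lambda^{-1/3}\},\\
\lambda\int_\QQ\nu\int_{\Sigma_\lambda}g\ud p\lesssim M .
\end{gathered}
\end{equation}
Multiply \eqref{bil1} by $2\vt$, integrate over $0<\vt<\sqrt2$, and sum in $\mu$ and $\lambda$. This yields
\begin{equation}\label{wide}
\int_\QQ\iint\theta^2f(p)f(q)\ud q\ud p\lesssim\Big(\sum_\lambda w_\lambda\Big)^2\lesssim M^{2/3}.
\end{equation}
By \eqref{bil2} and \eqref{basic}, $I(\mu,\lambda)\lesssim\mu^{7/5}M^{4/5}\lambda^{-1}$. Also $I(\mu,\lambda)\le M$ and $\nu\le\sum_\mu n_\mu/\mu$. Hence
\begin{equation}\label{fric}
\lambda\int_\QQ\nu\,n_\lambda\lesssim\sum_\mu\min\Big\{\mu^{2/5}M^{4/5},\frac{\lambda M}\mu\Big\}\lesssim\lambda^{2/7}M^{6/7}.
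\end{equation}
This is needed because, for $\eps=1$, the last bound in \eqref{basic} says nothing about the set where $f$ is close to one.

Fix $\lambda\ge M^{2/3}$, so that $M\le\lambda^{2/7}M^{6/7}$. Let $\zeta$ be as in the proof of Proposition \ref{bilinear}. Let $\xi=\xi(p^0/\lambda)$ be a smooth cutoff, equal to one on $\{\lambda/2\le p^0\le4\lambda\}$ and supported in $\{\lambda/4\le p^0\le8\lambda\}$. Put $\delta=\lambda^{-5}$.

\begin{lemma}[Dissipation]\label{diss}
We have
\[
\lambda^2\int_\QQ\int\xi^2\frac{|\nabla f|_A^2}{f+\delta}\ud p\lesssim\lambda^{2/7+\eta}M^{6/7}.
\]
\end{lemma}

\begin{proof}
Let $\beta(z)=\int_0^z\log(1+s/\delta)\ud s$ and $\Xi(z)=\int_0^z\beta''(s)G(s)\ud s$. On the range of $f$,
\[
0\le\Xi(z)\le z,\qquad \beta(z)+z\beta'(z)+(z+\delta)\beta'(z)^2\lesssim\lambda^\eta z .
\]
Multiplying \eqref{eq} by $\xi^2\beta'(f)$ gives
\begin{multline*}
\frac{\ud}{\ud t}\iint\xi^2\beta(f)+\iint\xi^2\frac{|\nabla f|_A^2}{f+\delta}\\
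=\iint\Big[\Xi(f)\dv(\xi^2B)-2\xi\beta'(f)\nabla\xi\cdot(A\nabla f+Bg)\Big].
\end{multline*}
On $\supp\xi$, by \eqref{divB}, \eqref{near} and Lemma \ref{far},
\[
|\nabla\xi|_A^2\lesssim\lambda^{-1}+\lambda^{-2}n,\qquad |\dv B|+|B\cdot\nabla\xi|\lesssim\lambda^{-1}(1+\nu).
\]
Absorb the term with $A\nabla f$ by Young's inequality and integrate in time. The quantity in the lemma is then bounded by a constant times
\[
\lambda^\eta\Big(M+\lambda\int_\QQ\nu\int_{\supp\xi}f\ud p\Big),
\]
and \eqref{fric} finishes the proof.
\end{proof}

For $\lambda^{-1}\le\vt\le1$ and $\omega\in\mathbb S^2$ we define a cap, and the angular diffusion that takes place in it:
\begin{gather*}
C_\omega=\{p:\ \lambda/2\le p^0\le4\lambda,\ |\hp-\omega|\le6\vt\},\\
y_\omega=\vt^{-2}\int_\QQ\int_{C_\omega}\int_{r\ge1}\theta^2f(p)g(q)\ud q\ud p .
\end{gather*}
The next lemma is an analogue of the fact that a planar Brownian motion spends a time of order at most $\vt^{2-\eta}$ in a disc of radius $\vt$.

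\begin{lemma}[Diffusion in one cap]\label{loctime}
Uniformly in $\vt$ and $\omega$, we have $y_\omega\lesssim\lambda^{2\eta}M$.
\end{lemma}

\begin{proof}
Let $u=\sqrt{1-\vt^2}\,\omega$, $\ell_p=p^0-u\cdot p$, and
\[
\phi=\frac{\ell_p}{p^0}=\frac12\Big(|\hp-u|^2+\vt^2+(p^0)^{-2}\Big).
\]
Then $0<\phi\le2$, and $\phi\approx\vt^2$ on $C_\omega$. The function $\psi=\xi^2\phi^\eta$ is regular, because the first two hyperbolic derivatives of $\log\ell$ and of $\log p^0$ are bounded.

Let $r\ge1$. Then $\theta^2\le\Lambda\sinh^2r\lesssim1$ and $\Lambda(q^0)^2\lesssim1$. Applying \eqref{id3} to $\ell$ and to $p^0$, we get
\[
\LL\log\phi=\Lambda\Big(\frac{\vt^2\sinh^2r+\ell_q^2}{\ell_p^2}-\frac{\sinh^2r+(q^0)^2}{(p^0)^2}\Big)\ge\frac1{(p^0)^2}\Big(\frac{\vt^2\theta^2}{\phi^2}-C\Big).
\]
Completing a square, we also have
\[
\phi^{-\eta}\LL\psi=\eta\xi^2\LL\log\phi+|\eta\xi\nabla\log\phi+2\nabla\xi|_\Phi^2-4|\nabla\xi|_\Phi^2+\LL(\xi^2).
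\]
With Lemma \ref{far} it follows that
\[
\lambda^2\LL\psi\ge c\,\vt^{2\eta-2}\theta^2\mathbf 1_{C_\omega}-C\mathbf 1_{\supp\xi},\qquad |b\cdot\nabla\psi|\lesssim\frac{\mathbf 1_{\supp\xi}}{\lambda q^0}.
\]
Insert $\lambda^2\psi$ in \eqref{weak} and integrate over $\QQ$. The positive term is $c\,\vt^{2\eta}y_\omega$. The terms at times $0$ and $T$, the region $r\le1$, the negative part of $\LL\psi$ and the term with $b$ are all $O(M)$, by \eqref{near} and \eqref{basic}. Since $\vt\ge\lambda^{-1}$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{integral}]
For dyadic $\vt\in[\lambda^{-1},1]$, let $I_\vt$ be the part of $I(\lambda,\lambda)$ that comes from pairs with $\vt\le\theta<2\vt$. Let $\omega$ run over a maximal $\vt$-separated subset of $\mathbb S^2$. The caps $C_\omega$ have bounded overlap. By \eqref{theta}, each pair counted in $I_\vt$ satisfies $|\hp-\omega|\le5\vt$ and $|\hq-\omega|\le5\vt$ for some $\omega$.

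\smallskip\noindent\emph{Step 1: the rescaled tensor.}
Let $\chi\ge0$ be a smooth cutoff, equal to one on $[0,5]$ and zero on $[6,\infty)$. Set
\[
\zeta_\omega=\zeta\,\chi(|\hp-\omega|/\vt),\qquad\TT_\omega=\int\zeta_\omega V\otimes Vf\ud p .
\]
Complete $\omega$ to an orthonormal basis $\omega,\omega',\omega''$, and define the matrix $W$ by
\[
WV=\Big(1,\ \frac{\hp\cdot\omega'}\vt,\ \frac{\hp\cdot\omega''}\vt,\ \frac{1-\hp\cdot\omega}{\vt^2}\Big).
\]
Then $|\det W|=\vt^{-4}$. The factors of $\vt$ in Lemmas \ref{serre} and \ref{det} cancel, and we obtain
\begin{equation}\label{caps}
I_\vt\lesssim\sum_\omega[W\TT_\omega]^{4/3}.
\end{equation}

\smallskip\noindent\emph{Step 2: the divergence.}
Let $\psi$ be a component of $\zeta_\omega WV$. We have $2(1-\hp\cdot\omega)=|\hp-\omega|^2+(p^0)^{-2}$ and $\lambda\vt\ge1$. So $\psi$ is a function of $p^0/\lambda$ and $(\hp-\omega)/\vt$ with bounded $C^1$ norm, and it is supported in $C_\omega$. In particular $|\psi|+|\nabla\psi|_H\lesssim1$. By \eqref{near} and Lemma \ref{far},
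\[
|\nabla\psi|_A^2\lesssim\frac1\lambda+\frac n{\lambda^2}+\frac1{\lambda^2\vt^2}\int_{r\ge1}\theta^2g(q)\ud q\lesssim1+n,\qquad|B\cdot\nabla\psi|\lesssim\frac{1+\nu}\lambda .
\]
The corresponding component of $\Dv(W\TT_\omega)$ is $-\int\nabla\psi\cdot(A\nabla f+Bg)\ud p$. Apply the Cauchy--Schwarz inequality to the first term, with weight $f+\delta$. This gives
\[
\lambda^2[W\TT_\omega]\lesssim d_\omega+(d_\omega y_\omega)^{1/2},
\]
where
\begin{multline*}
d_\omega=\lambda^2\int_{\T^3}\int_{C_\omega}\big(f(0)+f(T)\big)\ud p\ud x\\
+\lambda^2\int_\QQ\int_{C_\omega}\Big(\frac{|\nabla f|_A^2}{f+\delta}+f+\frac{nf}{\lambda^2}+\frac{\nu g}\lambda+\delta(1+n)\Big)\ud p .
\end{multline*}

\smallskip\noindent\emph{Step 3: summation.}
Lemma \ref{diss} and \eqref{basic} give $\sum d_\omega\lesssim\lambda^{2/7+\eta}M^{6/7}$. Lemma \ref{loctime} and \eqref{wide} give
\[
\sum_\omega y_\omega^2\le\max_\omega y_\omega\sum_\omega y_\omega\lesssim\lambda^{2\eta}M^{5/3}\vt^{-2}.
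\]
By \eqref{caps} and H\"older's inequality,
\begin{align*}
I_\vt&\lesssim\lambda^{-2/3}\Big[\Big(\sum d_\omega\Big)^{4/3}+\Big(\sum d_\omega\Big)^{2/3}\Big(\sum y_\omega^2\Big)^{1/3}\Big]\\
&\lesssim\lambda^{2\eta}\Big(\lambda^{-2/7}M^{8/7}+\lambda^{-10/21}M^{71/63}\vt^{-2/3}\Big).
\end{align*}
Let $\vt_0\ge\lambda^{-1}$, and sum over the dyadic $\vt\in[\vt_0,1]$. The remaining pairs have $\theta\le2\vt_0$, and we count them with \eqref{cone} and \eqref{basic}. We obtain
\[
I(\lambda,\lambda)\lesssim\lambda^{3\eta}\Big(\lambda^{-2/7}M^{8/7}+\lambda^{-10/21}M^{71/63}\vt_0^{-2/3}+\vt_0^2\min\{\lambda^2,\lambda M\}\Big).
\]
Choose $\vt_0$ to make the last two terms equal. Then $\vt_0^{8/3}\ge\lambda^{-52/21}$, so that indeed $\vt_0\ge\lambda^{-1}$. Their common value is
\[
\lambda^{-5/14}M^{71/84}\min\{\lambda^2,\lambda M\}^{1/4}=M^{83/84}\min\big\{(\lambda/M)^{1/7},(M/\lambda)^{3/28}\big\}.
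\]
Since $\eta$ is arbitrary, the proof is complete.
\end{proof}

\begin{proposition}[Moments]\label{moments}
For every $m$ we have $E(\lambda)\lesssim_m\lambda^{-m}$ for $\lambda\ge1$.
\end{proposition}

\begin{proof}
By \eqref{bil2} and \eqref{basic}, $I(\lambda,\lambda)\lesssim\lambda^{6/5}$. Use this for $\lambda<M^{2/3}$, and use Proposition \ref{integral} with $\eta=1/200$ for the other $\lambda$. Summing geometric series gives
\[
\int_\QQ n^2\le\Big(\sum_\lambda I(\lambda,\lambda)^{1/2}\Big)^2\lesssim M^{4/5}+M^{20/21+\eta}+M^{83/84+\eta}.
\]
Next take $\psi=(p^0)^2$ in \eqref{weak}. For $r\ge1$, Lemma \ref{far} gives $\LL\psi\le C$ and $-b\cdot\nabla\psi\le C$. As in \eqref{near}, the region $r\le1$ contributes $O(\int p^0f\ud p)$. Hence the second moment is $O(1+\int_\QQ n^2)$. We conclude that $M\lesssim M^{83/84+1/200}$, and so $M\lesssim1$.

Proposition \ref{integral} now gives $I(\lambda,\lambda)\lesssim\lambda^{-1/10}$. By the Cauchy--Schwarz inequality and Lemma \ref{mass}, $E(\lambda)\lesssim\lambda^{-2-1/20}$.

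Finally, suppose that $E(\lambda)\lesssim\lambda^{-m}$ for some $m>2$. For $\mu\le\lambda$, the bound $n_\mu\lesssim\mu^3$ and \eqref{bil2} give
\[
I(\mu,\lambda)\lesssim\min\big\{\mu^3\lambda^{-m},\ \mu^{(9-2m)/5}\lambda^{(3-4m)/5}\big\}\lesssim\lambda^{2-m}\big(\lambda^{-1/2}+\lambda^{-(m-2)/5}\big).
\]
Here we used the first entry for $\mu\le\lambda^{1/2}$ and the second otherwise. Since $I$ is symmetric, summation gives $X(\lambda)\lesssim\lambda^{-m'}$ with $m'=m+\min\{\frac13,\frac{m-2}6\}$. By Lemma \ref{mass} the same bound holds for $N$. Iterating, we reach every exponent in finitely many steps.
\end{proof}

\section{Pointwise decay}\label{sec:point}

\begin{proof}[Proof of Proposition \ref{decay}]
We may assume $m\ge8$. Define $P$ by $P^m=\sup_{t\le T}\|f(t)\|_{L^\infty_m}$. We want to bound $P$, so we may assume that it exceeds any given constant of the allowed kind. From $f\lesssim\min\{1,(P/p^0)^m\}$ and Lemma \ref{eucl} we have
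\begin{equation}\label{crude}
n\lesssim P^3,\qquad\nu\lesssim P^2,\qquad|A|+|\dv A|\lesssim P^2p^0a^{1/3},\qquad A\gtrsim P^{-5}a^2\Id .
\end{equation}

\smallskip\noindent\emph{Step 1: the drift.}
By \eqref{theta} and \eqref{cone}, $\int_{\Sigma_\mu}\theta^{-2}\ud q\lesssim\mu^3\log(2\mu)$. Hence
\[
\int\frac{f(q)}\gamma\ud q\lesssim\frac{P^2\log P}{p^0}.
\]
From now on we work in the region $p^0\ge P^{3/4}$. There Lemma \ref{far}, \eqref{geom} and \eqref{divB} give
\begin{equation}\label{drift}
2\nu-Cp^0\le B\cdot\nabla p^0\le CP^2,\qquad0\le p^0\dv B\le6\nu+C .
\end{equation}
For $j\ge0$ let
\[
k_j=(2-2^{-j})\big(1+\|f_0\|_{L^\infty_m}\big)e^{C_1t}(p^0)^{-m}.
\]
If $k=k_j\le\frac14$, then $\frac12\le G'(k)\le1$, and \eqref{drift} gives
\[
\dv\big(BG(k)\big)\le k\Big(\frac{6\nu+C}{p^0}-\frac{m\nu}{p^0}+Cm\Big)\le C_1k=\partial_tk
\]
for a suitable constant $C_1$. We fix this $C_1$. Since $P$ is large, $k\le P^{-2}\le\frac14$ in our region. The function $h=f-k$ satisfies
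\begin{equation}\label{heq}
(\partial_t+\hp\cdot\nabla_x)h=\dv\Big(A\nabla h+B\big(1-\eps(f+k)\big)h\Big)+\mathfrak s,
\end{equation}
where $\mathfrak s=\dv(A\nabla k+BG(k))-\partial_tk\le\dv(A\nabla k)$.

Let $\chi_j$ be a smooth nondecreasing function of $e^{-C_2t}P^{-3/4}p^0$. We require it to be $0$ when this variable is at most $2-2^{-j}$, and $1$ when it is at least $2-\frac342^{-j}$. Its first two derivatives are $O(4^j)$. Since $-k\le1-\eps(f+k)\le1$ and $k\le P^{-2}$, by \eqref{drift} we can fix $C_2$ so that
\[
\partial_t\chi_j-\big(1-\eps(f+k_j)\big)B\cdot\nabla\chi_j\le0 .
\]

\smallskip\noindent\emph{Step 2: the $L^1$ estimate.}
Put
\[
u_j=(f-k_j)_+,\qquad U_j=\sup_{t\le T}\iint\chi_ju_j\ud p\ud x,\qquad R=R_j=2^jP .
\]
Note that $u_j=0$ at $t=0$. Below, exponents $C$ in $R^C$ depend only on $m$. Let
\[
\Omega(t,x)=\{p\in\supp\chi_{j+1}(t):f>k_{j+1}\},\qquad\sigma(t,x)=|\Omega\cap\{p^0\le R\}| .
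\]
Take $k=k_{j+1}$ in \eqref{heq}, and multiply by $\chi_{j+1}$ times a smooth monotone approximation of $\mathbf 1_{h>0}$. By Step 1 only the terms with $\dv(A\nabla\chi_{j+1})$ and $\dv(A\nabla k_{j+1})$ need to be estimated. On $\Omega$ we have $u_{j+1}+k_{j+1}=f$. So \eqref{crude} and Proposition \ref{moments} give, for every $L$,
\begin{equation}\label{L1}
U_{j+1}\le CR^2\int_\QQ a^{1/3}\int_\Omega p^0f\ud p\le CR^3\int_\QQ a^{1/3}\sigma+C_LR^{-L}.
\end{equation}

\smallskip\noindent\emph{Step 3: bounds for $\sigma$.}
We claim that
\begin{equation}\label{three}
\int_\QQ\sigma\lesssim R^CU_j,\qquad\int_\QQ a^2\sigma^{1/3}\lesssim R^CU_j,\qquad\int_\QQ\sigma^2\lesssim R^CU_j^{4/3}.
\end{equation}
Let $\tau(t,p)\in[0,1]$ be a smooth cutoff with first derivatives $O(R^C)$. We take it equal to one on $\supp\chi_{j+1}\cap\{p^0\le R\}$ and supported in $\{\chi_j=1,\ p^0\le2R\}$. Write $u=u_j$ and $v=\tau u$. On $\Omega\cap\{p^0\le R\}$ we have $v\ge k_{j+1}-k_j\ge R^{-m-1}$. This gives the first bound.

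Let $\varphi$ be a component of $V$. Take $k=k_j$ in \eqref{heq}, multiply by $2\varphi\tau^2u$, and integrate in $p$. On $\supp\tau$ the quantities $A$, $B$, $\dv B$ and $\mathfrak s$ are $O(R^C)$. In the drift term we write
\[
\big(1-\eps(f+k)\big)u\nabla u=\tfrac12(1-2\eps k)\nabla u^2-\tfrac\eps3\nabla u^3
\]
and integrate by parts. Since $u\le K$, Young's inequality gives
\begin{multline*}
\Big|\partial_t\int\varphi v^2\ud p+\dv_x\int\varphi\hp\,v^2\ud p+2\int\varphi\tau^2|\nabla u|_A^2\ud p\Big|\\
\le\int\tau^2|\nabla u|_A^2\ud p+CR^C\int\chi_ju\ud p .
\end{multline*}
The choice $\varphi=1$ shows that $\int_\QQ\int(\tau^2|\nabla u|_A^2+|\nabla v|_A^2)\ud p\lesssim R^CU_j$. By Sobolev's inequality,
\[
R^{-2m-2}\sigma^{1/3}\le\|v\|_{L^6_p}^2\lesssim\|\nabla v\|_{L^2_p}^2 .
\]
With the last bound in \eqref{crude}, this gives the second bound in \eqref{three}.

Using all four components $\varphi$, we see that $\TT=\int V\otimes V\,v^2\ud p$ satisfies $[\TT]\lesssim R^CU_j$. By \eqref{theta}, $\theta\ge(2R)^{-1}$ for any two points of $\supp v$. Lemmas \ref{det} and \ref{serre} therefore give $\int_\QQ(\int v^2\ud p)^2\lesssim R^CU_j^{4/3}$. This proves the third bound.

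\smallskip\noindent\emph{Step 4: iteration.}
By H\"older's inequality,
\[
\int_\QQ a^{1/3}\sigma\le\Big(\int_\QQ a^2\sigma^{1/3}\Big)^{1/6}\Big(\int_\QQ\sigma\Big)^{13/18}\Big(\int_\QQ\sigma^2\Big)^{1/9}.
\]
So \eqref{L1} and \eqref{three} imply, for some $C_3=C_3(m)$ and every $L$,
\[
U_{j+1}\le CR_j^{C_3}U_j^{28/27}+C_LR_j^{-L}.
\]
Let $L_0=27(C_3+1)$ and $L=L_0+1$. If $U_j\le R_j^{-L_0}$, then $U_{j+1}\le CR_j^{-L_0-1}\le R_{j+1}^{-L_0}$, because $P$ is large. Also $\chi_0$ is supported in $\{p^0\ge P^{3/4}\}$, so Proposition \ref{moments} gives $U_0\le P^{-L_0}$ for large $P$. Hence $U_j\to0$.

It follows that $(p^0)^mf\lesssim1$ for $p^0\ge2e^{C_2\bar T}P^{3/4}$. For smaller $p^0$ we use $f\le K$. Altogether $P^m\lesssim1+P^{3m/4}$, and so $P\lesssim1$.
\end{proof}

\section{Local existence and continuation}\label{sec:local}

In this section $x\in\T^3$ and $\eps\in\{0,1\}$. The methods are standard, because by Lemma \ref{eucl} the matrix $A$ is bounded and elliptic uniformly in $p$ when $f$ decays and $a$ is bounded below. We will use the equation in the form
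\begin{equation}\label{nondiv}
(\partial_t+\hp\cdot\nabla_x)f-A:D^2f-\big(\dv A+G'(f)B\big)\cdot\nabla f=G(f)\dv B .
\end{equation}

\subsection{Energy estimates}
Let $\Gamma^\alpha$ denote a product of $|\alpha|$ of the vector fields $\partial_{x_i}$ and $p^0\partial_{p_i}$. Write $|\Gamma^jh|=\sum_{|\alpha|\le j}|\Gamma^\alpha h|$ and
\[
\|h\|_{s,m}^2=\sum_{|\alpha|\le s}\|(p^0)^m\Gamma^\alpha h\|_{L^2_{x,p}}^2,\qquad m\ge4 .
\]
The fields $p^0\partial_{p_i}$ generate the Lorentz boosts. By \eqref{geom}, the bilinear maps $p^0\dv(A[h]\nabla f)$ and $p^0\dv(B[h]f)$ commute with boosts, so they obey the Leibniz rule for these fields. This is a form of the relativistic integration by parts of \cite{SG}. Consequently
\[
\Gamma^\alpha\dv(A[h]\nabla f)=\dv(A[h]\nabla\Gamma^\alpha f)+\sum c_{\alpha\beta\beta'}\dv(A[\Gamma^\beta h]\nabla\Gamma^{\beta'}f).
\]
The sum is over $|\beta|+|\beta'|\le|\alpha|$ with $|\beta'|<|\alpha|$, and the coefficients are polynomials in $\hp$. The same holds for $B$. The commutators of $p^0\partial_{p_i}$ with $\hp\cdot\nabla_x$ and with $\nabla_p$ are combinations of the $\partial_{x_j}$ and of the $\partial_{p_j}$, respectively, with coefficients of the same kind.

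Consider the linear equation
\begin{equation}\label{lin}
(\partial_t+\hp\cdot\nabla_x)f=\dv\big(A[G(h)]\nabla f+B[h]G(h)\big),
\end{equation}
and assume $c_0\Id\le A[G(h)]\le c_0^{-1}\Id$. Apply $\Gamma^\alpha$, multiply by $(p^0)^{2m}\Gamma^\alpha f$, and integrate by parts. This gives
\begin{equation}\label{energy}
\frac{\ud}{\ud t}\|f\|_{s,m}^2+c\|\nabla f\|_{s,m}^2\lesssim\|f\|_{s,m}^2+\sum\big\|(p^0)^m\,\KK|\Gamma^jh_1|\;|\Gamma^lh_2|\big\|_{L^2}^2 .
\end{equation}
In the sum $j+l\le s$. Either $(h_1,h_2)=(G(h),\nabla f)$ and $l\le s-1$, or $(h_1,h_2)=(h,G(h))$. To estimate these products we use
\begin{equation}\label{schur}
\KK h\lesssim\|h\|_{L^1_p}+\KK_0h,\qquad\|h\|_{L^1_p}+\|\KK_0h\|_{L^\varrho_p}\lesssim\|(p^0)^4h\|_{L^\varrho_p}\quad(2\le\varrho\le\infty).
\end{equation}
Here $\KK_0$ is the part of $\KK$ with $r\le1$, and its bound follows from Schur's test.

\begin{lemma}[Uniqueness in cones]\label{unique}
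Let $f$ and $\tilde f$ be classical solutions, not necessarily periodic, and suppose that $A[G(f)]\ge c_0\Id$ with $c_0>0$. If $f=\tilde f$ for $t=0$ and $|x|\le R$, then $f=\tilde f$ for $|x|\le R-t$.
\end{lemma}

\begin{proof}
The difference $w=f-\tilde f$ solves $(\partial_t+\hp\cdot\nabla_x)w=\dv(A[G(f)]\nabla w+J)$, where
\[
J=A[G(f)-G(\tilde f)]\nabla\tilde f+B[w]G(\tilde f)+B[f]\big(G(f)-G(\tilde f)\big).
\]
By \eqref{schur}, $\|(p^0)^4J\|_{L^2_p}\lesssim\|(p^0)^4w\|_{L^2_p}$ at each $(t,x)$. Multiply by $(p^0)^8w$ and integrate over $p$ and $|x|\le R-t$. The flux through the lateral boundary has a good sign because $|\hp|<1$. Gronwall's inequality gives $w=0$.
\end{proof}

This argument uses only that $(p^0)^4$ times $f$, $\tilde f$ and $\nabla\tilde f$ are bounded in $L^2_p\cap L^\infty_p$, and it works equally on the whole torus.

\begin{lemma}[Tame estimate]\label{tame}
Let $s\ge8$, and let $f$ solve \eqref{eq} on a bounded interval $[0,T_1)$ with $\|f\|_{s,m}$ locally bounded. Suppose that on the whole interval $A\ge c_0\Id$ with $c_0>0$, and $f,\nabla f$ are bounded in $L^\infty_{m+8}$. Then $\|f\|_{s,m}$ is bounded on $[0,T_1)$.
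\end{lemma}

\begin{proof}
Each of our vector fields has bounded divergence and maps $p^0$ to $O(p^0)$. The usual proof of the Gagliardo--Nirenberg inequality by integration by parts therefore gives, for $0\le j\le s'$ and $s'\ge1$,
\[
\big\|(p^0)^{m+8(1-j/s')}|\Gamma^jh|\big\|_{L^{2s'/j}}\lesssim\|h\|_{L^\infty_{m+8}}^{1-j/s'}\|h\|_{s',m}^{j/s'}.
\]
In particular $\|G(f)\|_{s,m}\lesssim\|f\|_{s,m}$. Take $h=f$ in \eqref{energy}, and let $s'=j+l$ and $\varrho=2s'/j$; the term with $s'=0$ is bounded. By \eqref{schur},
\[
\big\|(p^0)^{-8j/s'}\KK|\Gamma^jh_1|\big\|_{L^\varrho}\lesssim\big\|(p^0)^4|\Gamma^jh_1|\big\|_{L^\varrho}.
\]
H\"older's inequality then bounds each product in \eqref{energy} by a constant times $\|h_1\|_{s',m}^{j/s'}\|h_2\|_{s',m}^{l/s'}$. This is $O(\|f\|_{s,m})$ unless $h_2=\nabla f$ and $s'=s$. In that case $l<s$, and Young's inequality absorbs $\|\nabla f\|_{s,m}$ into the left side. We conclude by Gronwall's inequality.
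\end{proof}

\begin{proposition}[Local existence]\label{local}
Every admissible datum on $\T^3\times\R^3$ has a classical solution on some interval $[0,t_0]$ with $t_0>0$.
\end{proposition}

\begin{proof}
For each $x$ the function $f_0(x,\cdot)$ takes values in $(0,1)$ on an open set. By compactness $a(0,x)$ is bounded below, and by \eqref{lower}, $A[G(f_0)]\ge2c_0\Id$ for some $c_0>0$.

Fix $s\ge8$ and $m\ge4$. In each product in \eqref{energy}, either $j\le s-4$ or $l\le3$. In the first case $\KK|\Gamma^jh_1|\lesssim\|h_1\|_{s,m}$ by Sobolev embedding. In the second case $(p^0)^m|\Gamma^lh_2|$ is bounded in $L^\infty_x(L^2_p\cap L^\infty_p)$ by $C\|h_2\|_{s-1,m}$, and we use \eqref{schur} with $\varrho=2$. Thus solutions of \eqref{lin} obey
\[
\frac{\ud}{\ud t}\|f\|_{s,m}^2\le C(\|h\|_{s,m})\big(1+\|f\|_{s,m}^2\big).
\]
This estimate is unchanged if a small multiple of $\Delta_xf$ is added to \eqref{lin}, so \eqref{lin} is solvable by vanishing viscosity.

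Iterate the map $h\mapsto f$ with datum $f_0$, starting from $h=f_0$. On a short interval the iterates satisfy $\|f\|_{s,m}\le\|f_0\|_{s,m}+1$. The equation then bounds $\partial_tf$ in $L^\infty_4$, so the condition $A[G(f)]\ge c_0\Id$ is also reproduced. The computation in Lemma \ref{unique} shows that the map is a contraction for $\sup_t\|\cdot\|_{0,4}$. We obtain a solution of \eqref{eq} with $\|f\|_{s,m}$ bounded, on an interval whose length depends only on $s$, $m$, $c_0$ and $\|f_0\|_{s,m}$.

Let $[0,t_0]$ be the interval obtained for $(s,m)=(8,4)$. There the coefficients of \eqref{nondiv} are bounded. The maximum principle gives $f\ge0$, $\eps f\le1$, and $f\le C_ke^{C_kt}(p^0)^{-k}$ for every $k$. Since $D^2f$ is bounded, $\nabla f$ also decays rapidly, by interpolation. By uniqueness and Lemma \ref{tame}, the solutions obtained for all other $(s,m)$ extend to $[0,t_0]$ and equal $f$. Hence $f$ is classical.
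\end{proof}

\subsection{Continuation}
\begin{proposition}\label{cont}
Let $f$ be a periodic classical solution on $[0,T_1)$, $T_1<\infty$, with an admissible datum. Suppose that $f$ is bounded in $L^\infty_m$ for every $m$. Then $A\ge c_0\Id$ on $[0,T_1)$ for some $c_0>0$, and $f$ extends as a classical solution beyond $T_1$.
\end{proposition}

\begin{proof}
\emph{Step 1: ellipticity.}
The coefficients of \eqref{nondiv} are bounded, and its right side is nonnegative. By continuity, $a$ is bounded below on some interval $[0,2t_1]$, so $A$ is elliptic there. Bony's strong maximum principle \cite{Bony} says that an interior zero of a nonnegative supersolution propagates along the directions of diffusion. So $f(t_1,x,p)=0$ would imply $f(t_1,x,\cdot)\equiv0$, which is impossible. Hence $f(t_1)>0$ everywhere.

Choose $R$ such that $f\le\frac12$ for $p^0\ge R$. For large $C$, the left side of \eqref{nondiv}, as a linear operator, is nonpositive on
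\[
\phi=e^{-p^0-Ct}-\tfrac12e^{-R-1-CT_1}.
\]
The set $\{\phi>0\}$ is bounded, so $c\phi\le f$ at time $t_1$ for some $c>0$. By comparison this holds on $[t_1,T_1)$. Thus $g$ is bounded below on $\{R\le p^0\le R+1\}$, and \eqref{lower} gives $A\ge c_0\Id$.

\smallskip\noindent\emph{Step 2: H\"older continuity.}
As in \cite{HSTT}, we pass from momentum to velocity. Fix $(t_*,x_*,p_*)$ with $t_*\ge T_1/4$, and write $\lambda=p_*^0$. The matrix $J=D\hp(p_*)$ has eigenvalues $\lambda^{-1},\lambda^{-1},\lambda^{-3}$. Set
\[
v=J^{-1}(\hp-\hp_*),\qquad y=J^{-1}\big(x-x_*-(t-t_*)\hp_*\big).
\]
We have $|D^2\hp|+|D^3\hp|\lesssim\lambda^{-2}$ near $p_*$. So on $|p-p_*|\le c/\lambda$ the map $p\mapsto v$ satisfies $|Dv-\Id|\le\frac12$ and $|D^2v|+|D^3v|\lesssim\lambda$. In these variables
\[
(\partial_t+v\cdot\nabla_y)f=\dv_v(\tilde A\nabla_vf)+\tilde b\cdot\nabla_vf+\tilde s .
\]
Here $\tilde A=Dv\,A\,Dv^\top$ is bounded and elliptic uniformly in $p_*$, while $|\tilde b|\lesssim\lambda$ and $|\tilde s|\lesssim1$. For such equations with bounded coefficients on the unit kinetic cylinder, \cite[Theorem 1.4]{GIMV} bounds an interior H\"older norm of $f$ by $\|f\|_{L^2}+\|\tilde s\|_{L^\infty}$. The exponent and the constant depend only on the ellipticity and the bound for the drift.

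We apply this after rescaling a cylinder of radius comparable to $1/\lambda$ to unit size, which makes the drift bounded. In the original variables, $f$ is then locally H\"older continuous in $(t,x,p)$, with a fixed exponent and with constant $O((p^0)^C)$. By interpolation with the decay of $f$, there is $\alpha>0$ such that every $(p^0)^mf$ is bounded in $C^\alpha$ for $T_1/3\le t<T_1$.

\smallskip\noindent\emph{Step 3: the gradient.}
In the integrals that define $A$, $\dv A$, $B$ and $\dv B$, change variables by the boost that sends $0$ to $p$. This makes the singularity of the kernels independent of $p$. It follows that the coefficients and the right side of \eqref{nondiv} have local $C^\alpha$ norms $O((p^0)^C)$.

The interior Schauder estimate for Kolmogorov equations \cite{DP} bounds $D_v^2f$ by the supremum of $f$ and the H\"older norm of the source. Its constant depends on the ellipticity and the H\"older norms of the coefficients. We apply it in the variables $(t,y,v)$, after rescaling a cylinder of radius $c\lambda^{-C'}$. We take $C'$ so large that the rescaled coefficients have bounded H\"older norms. This gives $|D_v^2f|\lesssim\lambda^{C''}$ on a smaller cylinder of comparable size. Interpolating with the decay of $f$, we find that $\nabla f$ is bounded in every $L^\infty_m$ on $[T_1/2,T_1)$, and hence on $[0,T_1)$.

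By Lemma \ref{tame} all the norms $\|f\|_{s,m}$ are bounded. So $f(t)$ converges in all of them as $t\uparrow T_1$. The limit is admissible by Step 1, and Proposition \ref{local} extends the solution.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{main}]
First let $f_0$ be periodic and $\eps\in\{0,1\}$. Proposition \ref{local} gives a classical solution. By the first assertion of Proposition \ref{cont}, $A$ is uniformly elliptic on compact time intervals. So the solution is unique by Lemma \ref{unique}, and it has a maximal interval $[0,T_*)$.

Suppose that $T_*<\infty$ and that $f$ is bounded. Proposition \ref{decay}, with $\bar T=T_*$, bounds $f$ in every $L^\infty_m$ on $[0,T_*)$. Proposition \ref{cont} then extends $f$, which is a contradiction. This proves (ii). When $\eps=1$ we have $f\le1$, and so $T_*=\infty$.

Now let $\eps=1$, and let $f_0$ be any admissible datum on $\R^3\times\R^3$. For $R\ge1$ choose a smooth cutoff $0\le\varphi_R(x)\le1$, equal to one for $|x|\le R$ and zero for $|x|\ge2R$. The function
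\[
\varphi_Rf_0+(1-\varphi_R)e^{-p^0}
\]
defines an admissible datum on the torus of side $6R$. Let $f^R$ be its global solution. By Lemma \ref{unique}, $f^{R'}=f^R$ on $\{|x|\le R-t\}$ whenever $R'\ge R$. These cones exhaust $[0,\infty)\times\R^3$, so the $f^R$ define a global classical solution with datum $f_0$. By the same lemma, any classical solution with this datum agrees with $f^R$ on its cone. This proves (i).
\end{proof}

\end{document}
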